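\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Eab}{E_{\mathrm{ab}}}
\newcommand{\Eirr}{E_{\mathrm{irr}}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\diag}{\operatorname{diag}}

\title{A linear genus bound for $SU(2)$-cyclic surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if $\frac pq$-surgery on a knot $K\subset S^3$ of genus $g\geq1$ is $SU(2)$-cyclic, then $|\frac pq|\leq 360g+C$ for an absolute constant $C$, provided that no $p$th root of unity is a repeated root of $\Delta_K(t^2)$. Linear growth in $g$ is optimal. The same bound holds, with no condition on $\Delta_K$, for the limit slope of every $SU(2)$-averse knot. We also show that such a surgery fixes the sign of certain Levine--Tristram signatures of $K$. The proofs use the Chern--Simons filtration on the instanton homology of connected sums with $S^1\times\Sigma$, as the genus of $\Sigma$ tends to infinity.
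\end{abstract}

\maketitle

\section{Introduction}

Rasmussen \cite{ras} proved that an integral lens space surgery on a knot of genus $g\geq1$ has slope at most $4g+3$ in absolute value. The torus knot $T_{2,2g+1}$ attains this bound.

We consider the same question for surgeries which are \emph{$SU(2)$-cyclic}, meaning that all $SU(2)$ representations of their fundamental groups have cyclic image. Lower bounds on such slopes are well developed. Kronheimer and Mrowka \cite{km} showed that $|\frac pq|>2$, and Baldwin and Sivek \cite{bs-stein,bs} showed that $|\frac pq|\geq 2g-1$ as long as $\Delta_K(t^2)$ does not vanish at a $p$th root of unity. Further restrictions appear in \cite{lin,ly,bas}. In the other direction, Sivek and Zentner \cite{sz} proved that the $SU(2)$-cyclic slopes of each nontrivial knot form a bounded set. Their argument rests on an arc of representations of unknown length, so it gives no estimate for the bound.

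We show that the genus controls the size of these slopes, as it does for lens spaces. Call a slope $\frac pq$ \emph{regular} for $K$ if no $p$th root of unity is a repeated root of $\Delta_K(t^2)$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every regular $SU(2)$-cyclic slope $r$ of every nontrivial knot $K\subset S^3$ satisfies
\[ |r|\leq 360\,g(K)+C. \]
\end{theorem}

Since $\Delta_K(1)=1$, no root of $\Delta_K(t^2)$ has prime power order. This gives the following.

\begin{corollary}
Let $K$ be nontrivial and let $|\frac pq|>360\,g(K)+C$. If $|p|$ is a prime power, or if $\Delta_K$ has no repeated cyclotomic factor, then $\pi_1(S^3_{p/q}(K))$ has an irreducible $SU(2)$ representation.
\end{corollary}

Theorem~\ref{thm:main} comes from a restriction on the Levine--Tristram signatures $\sigma_K$. Our convention is that the right-handed trefoil has signature $-2$.

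\begin{theorem}\label{thm:signature}
Let $r=\frac pq>0$ be a regular $SU(2)$-cyclic slope for a nontrivial knot $K$ of genus $g$. Let $\zeta=e^{2\pi i\alpha}$, $0<\alpha<1$, be the square of a $p$th root of unity, with $\Delta_K(\zeta)\neq0$. Then
\begin{enumerate}
\item $\sigma_K(\zeta)\leq0$;
\item $\sigma_K(\zeta)=0$ if $r\left(\alpha-\frac12\right)^2>\frac52g+11$.
\end{enumerate}
\end{theorem}

A nontrivial knot is \emph{$SU(2)$-averse} if infinitely many of its surgeries are $SU(2)$-cyclic. Their slopes then accumulate at a single rational number $r(K)$, the \emph{limit slope} \cite{sz}. For these knots regularity is not needed.

\begin{corollary}
Let $K$ be $SU(2)$-averse, mirrored if necessary so that $r(K)>0$. Then $r(K)\leq360\,g(K)+C$, every $SU(2)$-cyclic slope of $K$ is at most twice this bound, and $\sigma_K\leq0$ away from the roots of $\Delta_K$.
\end{corollary}

\begin{proof}
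As observed in the proof of \cite[Theorem~9.1]{sz}, there are $SU(2)$-cyclic slopes converging to $r(K)$ whose numerators are primes tending to infinity. Apply Theorems~\ref{thm:main} and \ref{thm:signature}(1) to them. By \cite[Theorem~1.4]{sz}, every $SU(2)$-cyclic slope lies within $r(K)$ of $r(K)$.
\end{proof}

We do not settle the conjecture of \cite{sz} that only torus knots are $SU(2)$-averse, and we do not know whether Theorem~\ref{thm:main} holds for irregular slopes. The coefficient $360$ is presumably far from optimal.

\begin{conjecture}
Every $SU(2)$-cyclic slope of a nontrivial knot $K$ satisfies $|r|\leq4g(K)+3$.
\end{conjecture}

\subsection*{Outline}
In Section~\ref{sec:background} we use a holonomy perturbation to replace the given surgery by an odd integral one, still having only abelian critical points.

In Section~\ref{sec:bounded} we define a filtered group $\cH(Y)$ from the instanton complexes of $Y\#(S^1\times\Sigma)$. It plays the role of equivariant instanton homology \cite{aub,me,dm}, and Proposition~\ref{prop:leading} is its localization theorem. Its advantage is that it involves no reducible connections, so large perturbations and the surgery triangle are available without new analysis. Our use of the Chern--Simons filtration is in the spirit of \cite{daemi,dlm}.

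Section~\ref{sec:comparison} embeds the group $\cH$ of a lens space into that of the surgery on $K$. At each abelian critical point, the leading term of this embedding is multiplication by $x^{-\sigma_K(\zeta)/2}$, where $x$ is a polynomial variable. This proves Theorem~\ref{thm:signature}(1). Signatures arise in a similar way in the singular instanton theory of Daemi and Scaduto \cite{ds}.

In Section~\ref{sec:vanishing} we show that the embedding misses no generator of sufficiently low filtration level, which proves Theorem~\ref{thm:signature}(2). A very large slope would therefore make $\Delta_K$ nonnegative at all the relevant roots of unity away from $-1$. Section~\ref{sec:alexander} rules this out by Fourier analysis.

\section{Background}\label{sec:background}

Write $Y_m(K)=-S^3_m(K)$, which is $(-m)$-surgery on the mirror of $K$, and let $U$ be the unknot. When $\Delta_K(e^{2\pi i\alpha})\neq0$ we put
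\[ h_K(\alpha)=-\tfrac12\sigma_K(e^{2\pi i\alpha})\in\Z. \]
With the symmetric normalization $\Delta_K(1)=1$, the sign of $\Delta_K(e^{2\pi i\alpha})$ is $(-1)^{h_K(\alpha)}$.

\subsection{Curves in the pillowcase}
A representation $\rho$ of the knot group has coordinates $(\alpha,\beta)\in[0,1]\times\R/2\Z$ if, after conjugation,
\[ \rho(\mu)=\diag(e^{\pi i\alpha},e^{-\pi i\alpha}),\qquad \rho(\lambda)=\diag(e^{\pi i\beta},e^{-\pi i\beta}). \]
Abelian representations have $\beta=0$, and can be limits of irreducibles only when $\Delta_K(e^{2\pi i\alpha})=0$. Irreducibles stay a definite distance from $\alpha=0$ and $\alpha=1$; see \cite[Proposition~2.1]{sz}. Near the abelian character at a simple root of $\Delta_K$, the irreducible $SU(2)$ characters form a single open arc converging to it \cite{hps}.

\begin{definition}
Let $N>0$ be an odd integer. A \emph{profile} of slope $N$ is a function $y$ with $y'>0$ such that $y(\alpha)-N\alpha$ is an odd $2$-periodic trigonometric polynomial of absolute value less than $2$. Define $\alpha_k\in(0,1)$ by $y(\alpha_k)=2k$, for $1\leq k\leq\frac{N-1}2$. The profile is \emph{nondegenerate} for $K$ if $\Delta_K(e^{2\pi i\alpha_k})\neq0$ for all $k$. It is \emph{free} if, in addition, no irreducible representation satisfies $\beta+y(\alpha)\in2\Z$.
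\end{definition}

A profile determines a holonomy perturbation of the Chern--Simons functional on $Y_N(K)$, supported in the surgery solid torus, whose critical points are the characters with $\beta+y(\alpha)\in2\Z$ \cite{bd,km}. If the functional is normalized to have period $1$, the class function defining the perturbation is
\[ \pm\frac12\int_0^\alpha(y(s)-Ns)\,ds \]
(compare \cite{kk}), so the perturbation has absolute value less than $1$. The critical set is compact and subanalytic, so there are finitely many critical values modulo $1$. The abelian critical points are the trivial connection and one point for each $\alpha_k$. They are nondegenerate when the profile is, since the curve is transverse to $\beta=0$ and the twisted cohomology of the knot exterior vanishes in the normal directions \cite{herald}.

\begin{lemma}\label{lem:profile}
Let $K$, $r$ and $\alpha$ be as in Theorem~\ref{thm:signature}. After possibly replacing $\alpha$ by $1-\alpha$, there is an odd $N\geq r$ and there are free profiles of slope $N$ having some $\alpha_k$ arbitrarily close to $\alpha$. They can be taken nondegenerate for any other given knot.
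\end{lemma}

\begin{proof}
We can arrange that $\alpha\in\frac2p\Z$. Choose $c\in\frac2q\Z\cap[0,2)$ with $r\alpha+c\in2\Z$, and let $N$ be the odd integer in $(r+c,r+c+2]$. Since $r$ is $SU(2)$-cyclic, the line defined by $y(s)=rs+c$ meets no irreducible. Modify $y$ very near $s=0$ and $s=1$, keeping it increasing, so that $y(0)=0$ and $y(1)=N$.

If the line passes through the abelian character at a root of $\Delta_K$, then that root is simple. The arc of irreducibles emanating from it lies on one side of the line, and we push the curve slightly to the other side. The curve now misses the closure of the irreducibles and all abelian characters at roots of $\Delta_K$. This is an open condition, so a generic approximation by a profile has the required properties.
\end{proof}

\subsection{Instanton homology}
Let $Z_G=S^1\times\Sigma_G$, where $\Sigma_G$ has genus $G$, with the bundle whose class $w$ is dual to $S^1\times\{\mathrm{pt}\}$. Let $I_G(Y)$ be the instanton homology over $\C$ of $Y\#Z_G$ \cite{don}. We enlarge the determinant-one gauge group by the class dual to $\Sigma_G$, so that this group is $\Z/4$-graded and $I_1(Y)=I^\#(Y)$. The bundle on $Y$ will be trivial, except on $Y_0(K)$, where it is the admissible one.

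The $\mu$-classes of $\Sigma_G$, of a point, and of curves in $\Sigma_G$ give an action on $I_G(Y)$ of
\[ A_G=\C[a,u]\otimes\Lambda(\psi_1,\dots,\psi_{2G}),\qquad \deg a=2,\quad\deg u=4,\quad\deg\psi_i=3. \]
We will use the following facts.
\begin{itemize}
\item[(F1)] The flat connections on $Z_G$ form a simply connected Morse--Bott manifold $M_G$ of dimension $6G-6$. The map $A_G\to H^*(M_G)$ is onto, and is an isomorphism in degrees less than $2G$ \cite{ab}.
\item[(F2)] The group $R_G=I_G(S^3)$ is a quotient ring of $A_G$, through which the action on $I_G(Y)$ factors. The joint spectrum of $(a,u)$ on $R_G$ lies on the lines $u=\pm2$ and has at least $G-1$ points on each \cite{munoz}.
\item[(F3)] The relative invariant of $D^2\times\Sigma_g$ with the insertion $(u^2-4)^{\lceil g/2\rceil}$ is a linear combination of invariants with at least one insertion from $H_1(\Sigma_g)$ \cite{munoz,froyshov}.
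\item[(F4)] Let $b_G(Y)$ be the dimension of the kernel of $u^2-4$ on $I_G(Y)$. Then $b_G(Y)=\dim I^\#(Y)\cdot b_G(S^3)$. Indeed, $\dim I^\#(Y\#Z_G;w)=2b_G(Y)$, and $I^\#$ satisfies a K\"unneth formula \cite{scaduto}.
\end{itemize}

\begin{lemma}\label{lem:lspace}
Suppose that a knot $K$ of genus $g\geq1$ has a free profile of slope $N$. Then $N\geq2g-1$, and $\dim I^\#(Y_m(K))=m$ for all integers $m\geq2g-1$. The nonzero coefficients of $\Delta_K$ are alternately $+1$ and $-1$, beginning with the leading term $t^g$.
\end{lemma}

\begin{proof}
The perturbed critical set on $Y_N(K)\#Z_1$ is Morse--Bott and consists of a point and $\frac{N-1}2$ two-spheres. Hence $\dim I^\#(Y_N(K))\leq N$, and $Y_N(K)$ is an instanton L-space. By \cite[Theorem~1.15]{bs}, the positive instanton L-space slopes of $K$ are then exactly those in $[2g-1,\infty)$. The last assertion is Li and Ye's description of the Alexander polynomial of an instanton L-space knot \cite{ly}.
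\end{proof}

\section{Instanton chains of bounded level}\label{sec:bounded}

\subsection{The complex}
Fix $Y$, a metric on $Y$ minus a ball, and a perturbation on $Y$ which is either zero or given by a profile. For each $G$, add a generic perturbation whose size tends to zero as $G\to\infty$, so as to define the Floer complex of $Y\#Z_G$. The \emph{level} of a generator $\mathfrak a$ is
\[ \ell(\mathfrak a)=4\,\mathrm{CS}(\mathfrak a)-\tfrac12\gr(\mathfrak a), \]
where $\mathrm{CS}$ includes the perturbation. This is gauge invariant. We measure both terms from a fixed connection on $Y$, trivial if the bundle is, summed with the generator for the fundamental class of $M_G$. The level of a chain is the largest level of a generator appearing in it.

Let $W$ be a cobordism, summed with $[0,1]\times Z_G$ along an arc. By the index theorem, an instanton from $\mathfrak a$ to $\mathfrak b$ with index $i$ and topological energy $\kappa$ satisfies
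\begin{equation}\label{eq:level}
\ell(\mathfrak b)-\ell(\mathfrak a)=\tfrac i2-4\kappa+c_W.
\end{equation}
Here the standard instanton has $\kappa=1$, and $c_W$ is independent of $G$. We have $c_W=0$ if $W$ is a product, or if it is negative definite with $b_1=0$ and its ends are rational homology spheres with trivial bundles. We always have $\kappa\geq-o(1)$, except that interpolating between two perturbations lowers this bound by the supremum of their difference.

It follows that \emph{a chain map or chain homotopy defined on a fixed $W$, using a family of metrics of bounded dimension and insertions of bounded degree, raises the level by an amount bounded independently of $G$.}

Fix a nonprincipal ultrafilter on the set of all $G$. We identify sequences which agree for almost all $G$, and take limits along this ultrafilter.

\begin{definition}
Let $\cC(Y)$ be the complex of sequences $(z_G)$ of Floer chains on $Y\#Z_G$ whose levels are bounded above, and let $\cH(Y)$ be its homology. The level of $(z_G)$ is $\lim\ell(z_G)$, and the level of a homology class is the infimum of the levels of its representatives.
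\end{definition}

By the observation above, $\cH(Y)$ does not depend on the perturbation, although its filtration does, and cobordisms induce maps satisfying the composition law. These maps are linear over the ring $A$ of sequences in $A_G$ of bounded degree. Multiplication by $u$ raises the level by at most $2$. Let $\Psi\subset A$ consist of the sequences lying in the ideals $(\psi_1,\dots,\psi_{2G})$. Then
\[ S:=A/\Psi=\Bbbk[a,u], \]
where the field $\Bbbk$ is the ultrapower of $\C$.

Now take $Y=Y_N(K)$ with a nondegenerate profile. The possible levels form a discrete set, and the Chern--Simons filtration gives a spectral sequence. Its first page $E(Y)$ is the sum of the local Floer homologies of the critical components, and is graded by level.

The component over the trivial connection on $Y$ is $M_G$. The component over $\alpha_k$ is the $S^2$-bundle $P_G\to M_G$ of gluing parameters. We have $H^*(P_G)=H^*(M_G)[x]/(x^2-u)$, where $x$ is a nonzero multiple of the vertical Euler class. By Poincar\'e duality and (F1),
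\[ E(Y)=\Eab\oplus\Eirr,\qquad \Eab=A\oplus\bigoplus_{k=1}^{(N-1)/2}B_k,\qquad B_k=A[x]/(x^2-u). \]
Multiplication by $x$ is injective on $B_k$, and multiplication by $u$ is injective on $\Eab$. An element of degree $d$ in $B_k$ has level $\ell_k(K)+\frac d2$ for some number $\ell_k(K)$. The same description shows that $\cH(S^3)$ is free of rank one over $A$.

The summand $\Eirr$ is killed by a power of $u$. To see this, compute it using a small perturbation on $Y$ which makes the irreducibles nondegenerate. Their number does not depend on $G$. Each contributes the total space of the basepoint $SO(3)$-bundle over $M_G$, and $u$ pulls back to zero there.

\subsection{Crossing changes}
Suppose that $J$ is obtained from $K$ by changing negative crossings to positive ones. Attaching $(-1)$-framed $2$-handles along crossing circles of linking number zero with the mirror of $K$ gives cobordisms
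\[ V_K\colon Y_m(K)\to Y_m(J). \]
They are negative definite when $m>0$.

\begin{lemma}\label{lem:crossing}
Fix a profile which is nondegenerate for both $K$ and $J$. The chain map induced by $V_K$ does not raise levels, and the resulting map on $E$ preserves each summand of $\Eab$. It acts on $A$ by $\pm1$, and on $B_k$ by a nonzero scalar times $x^{h_J(\alpha_k)-h_K(\alpha_k)}$.
\end{lemma}

\begin{proof}
The perturbation extends as a product over the surgery solid torus times an interval, so the first claim follows from \eqref{eq:level}. The map on $E$ is determined by the solutions of zero energy. The fundamental group of either knot exterior surjects onto that of the cobordism between the exteriors. Thus a zero-energy solution which is abelian at one end is abelian throughout, and these solutions form one copy of $M_G$ and one copy of $P_G$ for each $k$.

Because $V_K$ consists of $2$-handles, its twisted first cohomology injects into that of an end. So these spaces are cleanly cut out, and the map is multiplication by the Euler class of the obstruction bundle. Since $b^+(V_K)=0$, there is no obstruction over $M_G$. Over $P_G$ the obstruction bundle is $H^+(V_K;\C_\zeta)$ tensored with the vertical tangent line bundle, where $\zeta=e^{2\pi i\alpha_k}$.

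Finally, $H^2(V_K;\C_\zeta)$ has dimension $b_2(V_K)$. By the four-dimensional description of the Levine--Tristram signature, its signature exceeds the untwisted signature $-b_2(V_K)$ by $\sigma_K(\zeta)-\sigma_J(\zeta)$. Hence $\dim H^+(V_K;\C_\zeta)=h_J(\alpha_k)-h_K(\alpha_k)$.
\end{proof}

From now on, $J$ is obtained by making every crossing in a diagram of $K$ positive. The same projection carries a diagram of $U$, so we have both cobordisms $V_K$ and $V_U$ into $Y_m(J)$. All profiles will be nondegenerate for $K$ and $J$.

\begin{lemma}\label{lem:levels}
The element $1\in B_k$ has even Floer degree, for each of $K$, $U$ and $J$. Moreover,
\[ \ell_k(K)\leq N\alpha_k(1-\alpha_k)+5-h_K(\alpha_k). \]
\end{lemma}

\begin{proof}
Applying Lemma~\ref{lem:crossing} to $V_K$ and $V_U$ shows that $\ell_k(K)=\ell_k(U)-h_K(\alpha_k)$ and that the three parities agree. It remains to treat the unknot.

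On the disk bundle of Euler number $-N$ over $S^2$, the $k$th reducible instanton has energy $k^2/N$ and real normal index $4k-2$; see \cite{fs}. So for the unperturbed functional the degree is even, and the level is
\begin{equation}\label{eq:lens}
2k-1-\frac{4k^2}N=N\cdot\frac{2k}N\left(1-\frac{2k}N\right)-1.
\end{equation}
The critical point remains nondegenerate along the linear path from $N\alpha$ to $y$. Its critical value moves by less than $1$, so its level moves by less than $4$. Since $|\frac{2k}N-\alpha_k|<\frac2N$, replacing $\frac{2k}N$ by $\alpha_k$ in \eqref{eq:lens} changes it by at most $2$.
\end{proof}

\subsection{Leading terms}
The manifolds $M_G$ have odd cohomology, so we need a corrected notion of parity. Choose an orientation-preserving diffeomorphism $\varphi$ of $\Sigma_G$ which fixes a disk and whose square acts as $-1$ on $H_1(\Sigma_G)$. It extends to $Y\#Z_G$, to all of our cobordisms, and to their bundles. It acts on the local homology of $M_G$ or $P_G$ as $\pm\varphi^*$, so by (F1) its square acts as $(-1)^d$ on $H^d$. Put
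\[ \varepsilon=(-1)^{\gr}\varphi_*^2. \]
This operator commutes with $u$ and with cobordism maps of even degree. It anticommutes with differentials and with cobordism maps of odd degree. By Lemma~\ref{lem:levels}, it is the identity on the local homology of each abelian component, for every $G$.

We say that $v\in\cH(Y_N(K))$ has \emph{leading term} $\xi\in\Eab\smallsetminus\{0\}$ if $v$ is represented by a cycle whose class in $E$, at the level of that cycle, is $\xi$ modulo $\Eirr$.

\begin{proposition}\label{prop:leading}
For each of $K$, $U$ and $J$, a class has at most one leading term, and zero has none. If the profile is free, then $\cH$ has associated graded module $\Eab$, and so is a free $A$-module of rank $N$.
\end{proposition}

\begin{proof}
We claim that all boundaries in the spectral sequence lie in $\Eirr$. Suppose that this holds before a given page, so that the projection $\pi$ to $\Eab$ is defined on that page. Let $d$ be its differential, and let $\eta\in E$ survive to it. For large $j$ we have $u^j\eta\in\Eab$, so $\varepsilon$ fixes $u^j\eta$ and negates $d(u^j\eta)$. Therefore $u^j\pi(d\eta)=0$, and so $\pi(d\eta)=0$. This proves the claim by induction.

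Any chain in $\cC$ has finite level, so a cycle which bounds in $\cC$ gives a boundary on some finite page. Applying the claim to the difference of two representatives proves the first assertion. If the profile is free then $\Eirr=0$, so the spectral sequence degenerates. The levels of the generators are bounded below, which gives the second assertion.
\end{proof}

\section{Comparison with the unknot}\label{sec:comparison}

For any knot and any $m\geq1$, Floer's triangle \cite{bd,scaduto} has the form
\begin{equation}\label{eq:triangle}
\cdots\to I_G(S^3)\xrightarrow{\theta_m}I_G(Y_m)\xrightarrow{F_m}I_G(Y_{m-1})\xrightarrow{\delta_m}I_G(S^3)\to\cdots.
\end{equation}
We place the twisting of the bundle on $S^3$ when $m\geq2$, and on $Y_0$ when $m=1$. The maps $\theta_m$ have even degree, and for $m\geq2$ the map $F_m$ is even and $\delta_m$ is odd.

The proof of exactness in \cite{scaduto} is algebraic, given null-homotopies of consecutive composites and homotopies from the resulting secondary maps to $\pm\mathrm{id}$. All of these are defined by families of metrics of dimension at most two on fixed cobordisms. They therefore act on $\cC$, and \eqref{eq:triangle} remains exact with $\cH$ in place of $I_G$.

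We make one choice for later use. For odd $m\geq3$, the cobordism $Y_m\to Y_{m-2}$ consists of two $(-1)$-framed handles attached along meridians. It contains a sphere of self-intersection $-2$ which meets $Y_{m-1}$ in a meridian. Regluing the bundle along $Y_{m-1}$ by the nonzero element of $H^1(Y_{m-1};\Z/2)$ changes the value of $w_2$ on this sphere. We compose $F_m$ with the corresponding automorphism, if necessary, so that \emph{$w_2$ is nonzero on each of these spheres}. These automorphisms have even degree and extend over $V_K$.

\begin{lemma}\label{lem:onto}
For a knot of genus $g$, the polynomial $Q(u)=(u^2-4)^{\lceil g/2\rceil}$ annihilates $\cH(Y_0)$. Each map $F_m\colon\cH(Y_m)\to\cH(Y_{m-1})$ is onto.
\end{lemma}

\begin{proof}
For the unknot there are no flat connections on $Y_0$, so $\cH(Y_0)=0$. Otherwise we follow Fr{\o}yshov \cite{froyshov}, and stretch the neck around the capped-off Seifert surface in $[0,1]\times Y_0$. By (F3), $Q(u)$ is chain homotopic to a sum of operators, each involving a curve on that surface. These curves are null-homologous in $Y_0$, so the operators are null-homotopic. The homotopies raise the level by a bounded amount, since they involve only fixed cobordisms and the fixed complex of $S^1\times\Sigma_g$. This proves the first claim.

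Now let $v\in\cH(Y_{m-1})$. Then $Q(u)v$ lies in the kernel of $F_1\cdots F_{m-1}$, which has a finite filtration by submodules of the images of the $\theta_j$. Every element of $\cH(S^3)$ is killed by a power of $\varepsilon-1$, so the same is true of $Q(u)v$. It follows that $\delta_m(Q(u)v)$ is killed by powers of both $\varepsilon+1$ and $\varepsilon-1$, and is zero. As $Q(u)$ acts injectively on $\cH(S^3)\cong A$, we conclude that $\delta_m=0$.
\end{proof}

For $0\leq n\leq N$, define
\[ T_n(K)=\ker\big(F_{n+1}\cdots F_N\colon\cH(Y_N(K))\to\cH(Y_n(K))\big). \]
Lemma~\ref{lem:onto} gives $Q(u)\cH(Y_N(K))\subset T_0(K)$ and $T_0(U)=\cH(Y_N(U))$.

\begin{theorem}\label{thm:comparison}
Suppose that the profile is free for $K$. Then $h_K(\alpha_k)\geq0$ for all $k$, and there is an $A$-linear, level-preserving injection
\[ \Phi\colon\cH(Y_N(U))\to\cH(Y_N(K)) \]
with $\Phi(T_n(U))=T_n(K)$ for all $n$. Up to nonzero scalars, its associated graded map is the identity on $A$ and multiplication by $x^{h_K(\alpha_k)}$ on $B_k$.
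\end{theorem}

\begin{proof}
The handles of $V_K$ are disjoint from those defining the triangles, so $V_K$ commutes with $\theta_m$ and $F_m$ up to sign. On the $S^3$ term it is a blown-up cylinder, which acts invertibly. Hence $V_K$ maps the kernel of $F_m$ for $K$ onto the kernel of $F_m$ for $J$.

By induction, the same holds for the kernel of $F_{n+1}\cdots F_m$. Indeed, if $v$ is in this kernel for $J$, write $F_mv=V_Kv'$ with $v'$ in the preceding kernel for $K$. Lift $v'$ to $v''\in\cH(Y_m(K))$ using Lemma~\ref{lem:onto}. Then $v\mp V_Kv''$ lies in $\ker F_m$. Thus
\[ V_K(T_n(K))=T_n(J)=V_U(T_n(U)). \]

By Proposition~\ref{prop:leading}, each nonzero class for $K$ or $U$ has a leading term. By Lemma~\ref{lem:crossing}, its image for $J$ has a leading term at the same level. So $V_K$ and $V_U$ are injective on $\cH(Y_N)$, and we can set $\Phi=V_K^{-1}V_U$. If $v$ and $\Phi v$ have leading terms $\xi$ and $\xi'$, then the uniqueness of leading terms for $J$ shows that they have the same level, and that
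\[ x^{h_J(\alpha_k)-h_K(\alpha_k)}\,\xi'_k=x^{h_J(\alpha_k)}\,\xi_k\qquad\text{in }B_k, \]
up to a nonzero scalar. Taking $\xi_k=1$ gives $h_K(\alpha_k)\geq0$. Cancelling powers of $x$ then gives the formula for the associated graded map.
\end{proof}

Together with Lemma~\ref{lem:profile}, this proves Theorem~\ref{thm:signature}(1).

\section{Vanishing of signatures}\label{sec:vanishing}

In this section $K$ has genus $g\geq1$ and a free profile of slope $N$. We put $n=2g-1$, so that $n\leq N$ by Lemma~\ref{lem:lspace}. We will show that $T_n(U)$ contains all classes of low level, and that membership in $T_n(K)$ survives division by $u\pm2$.

\begin{lemma}\label{lem:low}
Every class in $\cH(Y_N(U))$ of level less than $\frac{N-n}4-\frac{13}3$ lies in $T_n(U)$.
\end{lemma}

\begin{proof}
With respect to the unperturbed functional, such a class has level less than $\frac{N-n}4-\frac13$. The cobordism $Y_N\to Y_n$ is negative definite, and it contains $\frac{N-n}2$ disjoint $(-2)$-spheres on which $w_2\neq0$.

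Each sphere forces energy almost $\frac18$; this estimate is also central to \cite{dlm}. Give the cobordism long necks along the copies of $\mathbb{RP}^3$ surrounding the spheres, with lengths independent of $G$. If an instanton has energy less than $\frac18$ on one of these necks, then it is nearly flat along some slice of that neck. By Chern--Weil theory, the energy inside the slice is then close to an odd multiple of $\frac18$, and it is also nonnegative up to an error tending to zero.

By \eqref{eq:level}, the cobordism map therefore lowers the level by at least $\frac{N-n}4$, up to an arbitrarily small error. The image of our class has level less than $-\frac13$. By \eqref{eq:lens}, every nonzero class in the unperturbed $\cH(Y_n(U))$ has level at least $-\frac13$, so the image is zero.
\end{proof}

\begin{lemma}\label{lem:injective}
For every $G$ and $n<m\leq N$, the map $\theta_m\colon R_G\to I_G(Y_m(K))$ is injective.
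\end{lemma}

\begin{proof}
Call a group \emph{even} if $\varepsilon-1$ is nilpotent on it. Both $R_G$ and $I_G(Y_N)$ are even, the latter because the profile is free. We argue by descending induction on $m$, assuming that $I_G(Y_m)$ is even.

The generalized eigenspaces of $\varepsilon$ split \eqref{eq:triangle} to give
\[ I_G(Y_{m-1})\cong\coker\theta_m\oplus\ker\theta_m \]
as $\C[u]$-modules. For a finite-dimensional module $L$, write $b(L)$ for the common dimension of the kernel and cokernel of $u^2-4$. By (F4) and Lemma~\ref{lem:lspace},
\[ b(\coker\theta_m)\geq b_G(Y_m)-b_G(S^3)=(m-1)\,b_G(S^3)=b_G(Y_{m-1}). \]
Hence $b(\ker\theta_m)=0$. Since $u^2-4$ is nilpotent on $R_G$, this forces $\ker\theta_m=0$, and then $I_G(Y_{m-1})$ is even.
\end{proof}

A bar will denote reduction modulo $\Psi$. Thus $\overline{\cH}=\cH(Y_N(K))/\Psi\cH(Y_N(K))$ is a free $S$-module. We write $\overline T$ for the image of $T_n(K)$ in it.

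\begin{proposition}\label{prop:saturated}
If $v\in\overline{\cH}$ and $Q(u)v\in\overline T$, then $v\in\overline T$.
\end{proposition}

\begin{proof}
For $n<m\leq N$, use Lemma~\ref{lem:onto} to lift $\theta_m(1)$ to $t_m\in\cH(Y_N(K))$. These classes generate $T_n(K)$. It is enough to treat one linear factor of $Q$ at a time, so suppose that
\[ (u-\eta)v=\sum_mc_m(a,u)\,\overline t_m,\qquad\eta=\pm2. \]
For almost all $G$, this relation holds in $I_G(Y_N)$ modulo the $\psi_i$. Its coefficients $c_{m,G}\in\C[a,u]$ have degree bounded independently of $G$.

For each point $(\lambda,\eta)$ of the joint spectrum, choose a nonzero $s\in R_G$ annihilated by $a-\lambda$, by $u-\eta$, and by every $\psi_i$. Multiplying the relation by $s$ gives
\[ \sum_mc_{m,G}(\lambda,\eta)\,s\,t_m=0. \]
Suppose that $m$ is the least index with a nonzero coefficient. Mapping to $I_G(Y_m)$ kills the terms with larger index and gives $\theta_m(s)=0$, contrary to Lemma~\ref{lem:injective}. So all of the coefficients vanish.

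By (F2), each polynomial $c_{m,G}(\,\cdot\,,\eta)$ now has at least $G-1$ zeros, and hence is zero when $G$ is large. Thus $u-\eta$ divides every $c_m$. Since $\overline{\cH}$ is free over $S$, we may cancel this factor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:signature}(2)]
Suppose that $r(\alpha-\frac12)^2>\frac52g+11$ and $\sigma_K(\zeta)\neq0$. By Lemma~\ref{lem:profile} and part (1), there is a free profile and an index $k$ with
\[ N\left(\alpha_k-\tfrac12\right)^2>\tfrac52g+11,\qquad h_K(\alpha_k)\geq1. \]
Choose $v\in\cH(Y_N(K))$ with leading term $1\in B_k$. The operator $Q(u)$ raises levels by at most $2g+2$. By Lemma~\ref{lem:levels}, the level of $Q(u)v$ is therefore at most
\[ N\alpha_k(1-\alpha_k)+2g+6<\frac N4-\frac g2-5<\frac{N-n}4-\frac{13}3. \]

Since $Q(u)v\in T_0(K)$, Theorem~\ref{thm:comparison} gives $Q(u)v=\Phi(v')$ for a class $v'$ of the same level. Lemma~\ref{lem:low} puts $v'$ in $T_n(U)$, so $Q(u)v\in T_n(K)$. By Proposition~\ref{prop:saturated}, $\overline v$ lies in $\overline T$, and hence in the image of $\overline\Phi$.

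The source and target of $\Phi$ have $A$-bases lifting homogeneous bases of $\Eab$, so reduction modulo $\Psi$ commutes with passing to associated graded modules. The associated graded map of $\overline\Phi$ is thus injective, and on the $k$th summand it is multiplication by $x^{h_K(\alpha_k)}$. It follows that the leading term $1$ of $\overline v$ is divisible by $x$ in $\overline B_k=\Bbbk[a,x]$. This is a contradiction.
\end{proof}

\section{The Alexander polynomial and the genus bound}\label{sec:alexander}

Call $\Delta(t)=\sum_{j=-g}^ga_jt^j$ a \emph{staircase polynomial} of degree $g$ if it is symmetric, $a_g=1$, and its nonzero coefficients are alternately $+1$ and $-1$. The partial sums $\sum_{j>s}a_j$ then equal $0$ or $1$. Letting $X$ be the set of $s\in\{\frac12,\frac32,\dots,g-\frac12\}$ for which the sum is $1$, we have $g-\frac12\in X$ and
\begin{equation}\label{eq:staircase}
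\Delta(e^{i\vartheta})=1-4\sin\frac\vartheta2\sum_{s\in X}\sin(s\vartheta).
\end{equation}

\begin{proposition}\label{prop:negative}
There is an absolute constant $g_0$ with the following property. If $\Delta$ is a staircase polynomial of degree $g\geq g_0$ and $m\geq100g$, then $\Delta(e^{i\vartheta})<0$ for some $\vartheta\in\frac{2\pi}m\Z$ with $|\vartheta|\leq\frac{5\pi}6$.
\end{proposition}

\begin{proof}
We first construct a nonnegative test function. Put
\[ D(\xi)=\frac{\xi\cos^2(\pi\xi/2)}{(1-\xi^2)^2},\qquad d(z)=D(5z/6). \]
Then $d$ is odd, it is nonnegative for $z\geq0$, and $d(\frac65)=\frac{\pi^2}{16}$. Let $\omega(\vartheta)$ equal $\cos(6\vartheta/5)$ for $|\vartheta|\leq\frac{5\pi}{12}$, and zero otherwise. The function $d(z)/z$ is a positive multiple of the Fourier transform of $\omega*\omega$, which is even and decreasing for $\vartheta>0$. Integration by parts therefore gives
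\[ d(z)=\int 2\sin\frac\vartheta2\,\sin(z\vartheta)\,f(\vartheta)\,d\vartheta, \]
where $f$ is a positive multiple of $-(\omega*\omega)'/\sin(\vartheta/2)$. This function is continuous, even, nonnegative, and supported in $[-\frac{5\pi}6,\frac{5\pi}6]$.

Its transform $\hat f(z)=\int f(\vartheta)\cos(z\vartheta)\,d\vartheta$ satisfies $\hat f(z-\frac12)-\hat f(z+\frac12)=d(z)$, so
\[ \hat f(z)=\sum_{s=\frac12,\frac32,\dots}d(z+s),\qquad\hat f(z)=O(z^{-2}). \]
At $z=0$, the first six terms are bounded above by
\[ 0.3841,\quad0.5786,\quad0.1836,\quad0.0009,\quad0.0188,\quad0.0043. \]
Comparison with the integral of $\xi/(\xi^2-1)^2$ bounds the remaining terms by $0.029$ in total. Hence $\hat f(0)<1.2$.

By \eqref{eq:staircase}, we have
\[ L(z):=\int\Delta(e^{i\vartheta})f(\vartheta)\cos(z\vartheta)\,d\vartheta=\hat f(z)+\sum_{s\in X}\big(d(z-s)-d(z+s)\big). \]
In particular $L(0)\leq\hat f(0)<1.2$. Put $z_0=g+\frac7{10}$. The terms $d(z_0+s)$ add up to at most $\hat f(z_0)$, and the terms $d(z_0-s)$ are nonnegative. Keeping only the one with $s=g-\frac12$ gives $L(z_0)\geq\frac{\pi^2}{16}$. Also $L(z)=\sum_ja_j\hat f(z+j)$, so $L(z)=O(g/z^2)$ for $|z|\geq2g$.

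Now use the Fej\'er kernel
\[ F(\tau)=1+2\sum_{j=1}^{49}(-1)^j\left(1-\frac j{50}\right)\cos(j\tau)\geq0. \]
By Poisson summation, replacing the integral defining $L(z)$ with its Riemann sum over $\frac{2\pi}m\Z$ yields $\sum_{\nu\in\Z}L(z+\nu m)$. Since $m\geq100g$, we obtain
\begin{align*}
\frac{2\pi}m\sum_{\vartheta\in\frac{2\pi}m\Z}\Delta(e^{i\vartheta})f(\vartheta)F(z_0\vartheta)
&=L(0)-\frac{49}{25}L(z_0)+O(1/g)\\
&\leq1.2-\frac{49\pi^2}{400}+O(1/g),
\end{align*}
with absolute implied constants. As $\frac{49\pi^2}{400}>1.209$, the sum is negative for large $g$. So $\Delta(e^{i\vartheta})<0$ at one of these points in the support of $f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After mirroring $K$ we may assume that $r=\frac pq>0$, and we may also assume that $r>200g$. The squares of the $p$th roots of unity are the $m$th roots of unity, where $m=p/\gcd(p,2)\geq r/2>100g$. Some nontrivial one of them is not a root of $\Delta_K$, so Lemmas~\ref{lem:profile} and \ref{lem:lspace} show that $\Delta_K$ is a staircase polynomial of degree $g$.

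If $g\geq g_0$, then Proposition~\ref{prop:negative} gives an $m$th root of unity $\zeta=e^{2\pi i\alpha}$ with $0<\alpha\leq\frac5{12}$ and $\Delta_K(\zeta)<0$. Then $h_K(\alpha)$ is odd, so $\sigma_K(\zeta)\neq0$. Theorem~\ref{thm:signature}(2) implies that
\[ r\leq144\left(\tfrac52g+11\right)=360g+1584. \]

There are finitely many staircase polynomials of degree $1\leq g<g_0$. Each is negative somewhere on the unit circle, since a nonzero, nonnegative trigonometric polynomial has $|a_g|<a_0$. For each one, fix a closed interval of positive length in $0<\alpha<\frac12$ on which it is negative. Once $r$ is large, this interval contains a point of $\frac1m\Z$, and Theorem~\ref{thm:signature}(2) bounds $r$ in terms of the interval and $g$. We take $C$ to be the largest of these finitely many bounds and $1584$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ab} M. F. Atiyah and R. Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London Ser. A 308 (1983).
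\bibitem{aub} D. M. Austin and P. J. Braam, \emph{Equivariant Floer theory and gluing Donaldson polynomials}, Topology 35 (1996).
\bibitem{bs-stein} J. A. Baldwin and S. Sivek, \emph{Stein fillings and $SU(2)$ representations}, Geom. Topol. 22 (2018).
\bibitem{bs} J. A. Baldwin and S. Sivek, \emph{Instantons and L-space surgeries}, J. Eur. Math. Soc. 25 (2023).
\bibitem{bas} G. Bascape, \emph{Some knots with no $SU(2)$-abelian surgeries}, arXiv:2608.20551.
\bibitem{bd} P. J. Braam and S. K. Donaldson, \emph{Floer's work on instanton homology, knots and surgery}, The Floer memorial volume, Birkh\"auser, 1995.
\bibitem{daemi} A. Daemi, \emph{Chern--Simons functional and the homology cobordism group}, Duke Math. J. 169 (2020).
\bibitem{dlm} A. Daemi, T. Lidman, and M. Miller Eismeier, \emph{Filtered instanton homology and cosmetic surgery}, arXiv:2410.21248.
\bibitem{dm} A. Daemi and M. Miller Eismeier, \emph{Instantons and rational homology spheres}, arXiv:2210.14071.
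\bibitem{ds} A. Daemi and C. Scaduto, \emph{Chern--Simons functional, singular instantons, and the 4-dimensional clasp number}, J. Eur. Math. Soc. 26 (2024).
\bibitem{don} S. K. Donaldson, \emph{Floer homology groups in Yang--Mills theory}, Cambridge University Press, 2002.
\bibitem{fs} R. Fintushel and R. J. Stern, \emph{Pseudofree orbifolds}, Ann. of Math. 122 (1985).
\bibitem{froyshov} K. A. Fr{\o}yshov, \emph{An inequality for the $h$-invariant in instanton Floer theory}, Topology 43 (2004).
\bibitem{herald} C. M. Herald, \emph{Legendrian cobordism and Chern--Simons theory on 3-manifolds with boundary}, Comm. Anal. Geom. 2 (1994).
\bibitem{hps} M. Heusener, J. Porti, and E. Su\'arez Peir\'o, \emph{Deformations of reducible representations of 3-manifold groups into $SL_2(\C)$}, J. Reine Angew. Math. 530 (2001).
\bibitem{kk} P. A. Kirk and E. P. Klassen, \emph{Chern--Simons invariants of 3-manifolds and representation spaces of knot groups}, Math. Ann. 287 (1990).
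\bibitem{km} P. B. Kronheimer and T. S. Mrowka, \emph{Dehn surgery, the fundamental group and $SU(2)$}, Math. Res. Lett. 11 (2004).
\bibitem{ly} Z. Li and F. Ye, \emph{$SU(2)$ representations and a large surgery formula}, arXiv:2107.11005.
\bibitem{lin} J. Lin, \emph{$SU(2)$-cyclic surgeries on knots}, arXiv:1307.0070.
\bibitem{me} M. Miller Eismeier, \emph{Equivariant instanton homology}, arXiv:1907.01091.
\bibitem{munoz} V. Mu\~noz, \emph{Ring structure of the Floer cohomology of $\Sigma\times S^1$}, Topology 38 (1999).
\bibitem{ras} J. Rasmussen, \emph{Lens space surgeries and a conjecture of Goda and Teragaito}, Geom. Topol. 8 (2004).
\bibitem{scaduto} C. W. Scaduto, \emph{Instantons and odd Khovanov homology}, J. Topol. 8 (2015).
\bibitem{sz} S. Sivek and R. Zentner, \emph{$SU(2)$-cyclic surgeries and the pillowcase}, arXiv:1710.01957.
\end{thebibliography}

\end{document}
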